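# A counterexample to Herman's conjecture on analytic KAM tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman's conjecture for invariant tori asserts that a Diophantine Lagrangian torus of a real analytic Hamiltonian is accumulated by a positive measure set of KAM tori, with no non-degeneracy assumption. We disprove it in every number of degrees of freedom $d\ge5$ and for every frequency vector. In our examples, almost every orbit leaves a fixed neighbourhood of the torus. For $d\ge6$ the Hamiltonian can be taken cubic in the actions, with almost every orbit escaping to infinity. For $d=4$ we give examples in which the invariant tori have density zero at the given torus.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let
$$H(\theta,r)=\omega\cdot r+O(|r|^2)\tag{1}$$
be real analytic near $\mathcal T_0=\mathbb T^d\times\{0\}\subset\mathbb T^d\times\mathbb R^d$. A *KAM torus* is an invariant Lagrangian torus on which the flow is conjugate to a Diophantine linear flow. Thus $\mathcal T_0$ is a KAM torus when $\omega$ is Diophantine.

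The following conjecture goes back to Herman's 1998 ICM lecture [H]. We state it as in [EFK], [FK] and [FF].

> **Conjecture.** If $\omega$ is Diophantine, the KAM tori of $H$ have positive Lebesgue measure in every neighbourhood of $\mathcal T_0$.

Fayad and Krikorian [FK] also ask whether these tori always have density one at $\mathcal T_0$, a property called *KAM stability*.

### Previous results

* The conjecture is true for $d=2$, and whenever the Birkhoff normal form is a function of $\omega\cdot r$ alone (Rüssmann [R]; see [EFK]).
* Eliasson, Fayad and Krikorian [EFK] proved it, with density one, when the Birkhoff normal form is non-degenerate in Rüssmann's sense. They also proved that $\mathcal T_0$ is always accumulated by KAM tori.
* There are $C^\infty$ counterexamples for $d\ge4$ [EFK] and for $d=3$ (Fayad and Saprykina [FS]).
* Farré and Fayad [FF] constructed analytic examples with $d\ge3$ whose invariant tori have measure zero. Their frequencies are extremely Liouville: they satisfy $|k_j|^{-1}\log|k_j\cdot\omega|\to-\infty$ along a sequence of integer vectors.
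* Analytic Diophantine tori can be Lyapunov unstable [FF], [FPSS]. These results produce drifting orbits, which can coexist with a positive measure set of tori.

To my knowledge, no analytic Diophantine example was known in which even KAM stability fails.

### New results

Permuting coordinates, we assume that $\omega_1\neq0$. No other condition on $\omega$ is needed. A *transitive Lagrangian torus* is an invariant embedded $C^1$ Lagrangian torus that contains a dense orbit. Every KAM torus is one.

**Theorem A.** *Let $d\ge5$. There are $r_0>0$ and a real analytic Hamiltonian (1), defined near $B=\mathbb T^d\times\{|r|\le r_0\}$, such that:*

1. *every transitive Lagrangian torus in $B$ lies in the hypersurface $\{\omega\cdot r=0\}$;*
2. *almost every point of $B$ leaves $B$, both in forward and in backward time.*

*In particular, the conjecture is false for every $d\ge5$ and every Diophantine $\omega$.*

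**Theorem B.** *Let $d\ge6$. There is a real analytic Hamiltonian (1) on $\mathbb T^d\times\mathbb R^d$, polynomial of degree at most three in $r$ and with complete flow, such that every transitive Lagrangian torus lies in $\{r_d=0\}$ and almost every orbit satisfies*
$$\liminf_{|t|\to\infty}|r(t)|/|t|>0 .$$

**Theorem C.** *Let $d=4$. There are $r_0>0$ and a real analytic Hamiltonian (1), defined near $B=\mathbb T^4\times\{|r|\le r_0\}$, with the following property. The set of points with $|r|\le\varepsilon$ whose forward or backward orbit stays in $B$ has measure $O(\varepsilon^N)$ for every $N$. In particular, KAM stability fails.*

Theorem A also gives counterexamples for analytic exact symplectic maps. Take the time-one map, and a neighbourhood $B'$ of $\mathcal T_0$ whose points stay in $B$ for $|t|\le1$. Almost every point of $B'$ leaves $B'$ under iteration.

We do not settle the conjecture for $d=3$ or $d=4$, nor its companion form for elliptic equilibria and fixed points. Positive solutions of Herman's conjecture have been announced in the preprints [G] and [GvS]. The theorem stated in [GvS] concerns elliptic equilibria, so our results do not contradict it. The assertion for tori, which is among the forms listed in [G], is refuted by Theorem A.

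### The method

Trujillo [T] proved that an analytic near-integrable system is determined by its KAM tori and their frequencies over a uniqueness set, for instance a set of positive measure. The reason is that the system can be recomputed from its conjugacy and its normal form. These are only Whitney smooth, but the result of the computation is analytic, and hence rigid.

A similar computation appears in our construction. If $\Gamma_c$ conjugates a vector field $X_c$ on a torus to the constant field $\Omega(c)$, the computation reads
$$X_c=(D\Gamma_c)^{-1}\Omega(c).\tag{2}$$
We prescribe a non-analytic curve $\Omega$ and build $\Gamma_c$ so that the singularities in $c$ cancel in (2). Liouville's theorem then forces $X_c$ to be a polynomial in $c$.

In one-frequency problems the resonances are real, and the KAM data are themselves quasi-analytic [CMS], [FKT]. When three frequencies move along a parabola, the resonant parameters are instead dense in $\mathbb C$. We show that each non-real resonance can carry a pole of the remaining frequencies. A series of such poles can be constant on an interval without being constant. This leads to the following statement.

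**Theorem D.** *Let $n\ge5$ and $\alpha\in\mathbb R^n\setminus\{0\}$. There are real analytic vector fields $X^{(1)},X^{(2)}$ on $\mathbb T^n$ such that, for every real $c\ne0$, the field*
$$X_c=\alpha+cX^{(1)}+c^2X^{(2)}$$
*is analytically conjugate to a constant field with rationally dependent components.*

Several ideas are borrowed. Series of simple fractions that vanish on an open set go back to Wolff [W]; see also [S]. Freezing different frequencies on overlapping intervals is the device behind the smooth examples of [EFK]. Polynomial frequency curves parametrized by a conserved action appear in [FF]. The gluing in Section 4 is in the spirit of Penrose's twistor construction [P] and of the dressing method [ZS]. The proofs below use no result from these papers.

**Notation.** We write $|\cdot|$ for the maximum norm on $\mathbb C^n$ and for the associated operator norm. We put $\|k\|=\sum|k_l|$, and $x\cdot y$ is the bilinear product. The standard basis is $e_1,\dots,e_n$, and $S_\rho=\{\theta\in\mathbb C^n:|\operatorname{Im}\theta|<\rho\}$. "Periodic" means $2\pi\mathbb Z^n$-periodic. A holomorphic map is *real* if it commutes with complex conjugation.

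## 2. Complex resonances

Fix $n\ge4$ and $\alpha\in\mathbb R^n$ with $\alpha_1\ne0$. Put
$$q(c)=\alpha+ce_2+c^2e_3,\qquad \Lambda=\mathbb Z^3\times\{0\}^{n-3},\qquad \Lambda^\perp=\{0\}^3\times\mathbb C^{n-3}.$$

A *resonance* is a pair $(z,k)\in\mathbb C\times\Lambda$ with $k\cdot q(z)=0$ and $k_3\operatorname{Im}z>0$. Since $k\cdot q$ is a real quadratic polynomial, we then have
$$k\cdot q(c)=k_3(c-z)(c-\bar z),\tag{3}$$
and $(\bar z,-k)$ is also a resonance.

For an integer $K\ge1$, let $Z_K$ be the set of $z$ with $|z|\le2$ that belong to a resonance $(z,k)$ with $|k_3|=K$. This set is invariant under conjugation.

**Lemma 1.** *There is $C\ge1$, depending only on $\alpha$, such that for all $K$:*

(a) *$\#Z_K\le CK^2$. Each $z\in Z_K$ determines its vector $k$, and $\|k\|\le CK$.*

(b) *Distinct points of $Z_K$ on the same side of $\mathbb R$ are at distance at least $1/(CK)$.*

(c) *If $|\zeta|\le1$, $0<w\le1$ and $K\ge Cw^{-4}$, there are $K$ distinct points $z\in Z_K$, all on the same side of $\mathbb R$, with $|z-\zeta|\le w$ and $|\operatorname{Im}z|\ge w/4$.*

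*Proof.* Comparing coefficients in (3), a non-real $z$ is a root of $k\cdot q$, where $k_3\neq0$, exactly when
$$\Big(\frac{k_1}{k_3},\frac{k_2}{k_3}\Big)=\Phi(z):=\Big(\frac{|z|^2+2\alpha_2\operatorname{Re}z-\alpha_3}{\alpha_1},\,-2\operatorname{Re}z\Big).$$
So $Z_K$ consists of the non-real $z$ with $|z|\le2$ and $\Phi(z)\in K^{-1}\mathbb Z^2$. The map $\Phi$ is an invertible affine function of $(\operatorname{Re}z,|z|^2)$. It is therefore injective on each of the upper and lower half-planes, and it is bounded and Lipschitz on $|z|\le2$. This gives (a) and (b).

For (c), assume by symmetry that $\operatorname{Im}\zeta\ge0$. Put $z_0=\zeta+iw/2=x_0+iy_0$. Let $x$ and $p$ be real numbers within $w^2/64$ of $x_0$ and $|z_0|^2$ respectively. Then
$$|p-x^2-y_0^2|\le w^2/16<y_0^2 .$$
Hence $y=\sqrt{p-x^2}$ is positive, and $|y-y_0|\le w/8$. The point $z=x+iy$ satisfies $(\operatorname{Re}z,|z|^2)=(x,p)$ and $|z-z_0|\le w/4$.

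It follows that the image under $\Phi$ of the disc $|z-z_0|\le w/4$ contains a square of side $c_0w^2$, where $c_0>0$ depends only on $\alpha$. If $K\ge Cw^{-4}$ with $C$ large, this square contains at least $(c_0w^2K-1)^2\ge K$ points of $K^{-1}\mathbb Z^2$. Their preimages in the disc have the required properties. ∎

A *pole system* is a finite or countable family $(z_j,k_j,\delta_j)_{j\in J}$, where each $(z_j,k_j)$ is a resonance and $\delta_j>0$, such that:

* the discs $D_j=\{|c-z_j|<2\delta_j\}$ have pairwise disjoint closures, contained in $\{|c|<1\}\setminus\mathbb R$;
* the family is invariant under $(z,k,\delta)\mapsto(\bar z,-k,\delta)$.

We write $j\mapsto\bar\jmath$ for this involution. A family of scalars or vectors $(v_j)$ is *symmetric* if $v_{\bar\jmath}=\overline{v_j}$.

## 3. A Wolff series with poles at resonances

**Lemma 2.** *Let $0<a<b<1$. There are a pole system, whose closed discs lie in $\{a<|c|<b\}$, and symmetric coefficients $A_j\in\mathbb C$ such that*
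$$\sum_j|A_j|^{1/2}\delta_j^{-2}e^{L\|k_j\|}<\infty\quad\text{for every }L>0,\tag{4}$$
*and*
$$W(c):=\sum_j\frac{A_j}{c-z_j}=\begin{cases}1,&|c|\le a,\\0,&|c|\ge b.\end{cases}\tag{5}$$

By (4), the series converges absolutely and uniformly outside the discs, and in particular on $\mathbb R$.

*Proof.* Let $R=(a+b)/2$, and let $N$ be a large integer. For $\nu\ge N$ put
$$w_\nu=\nu^{-2},\qquad K_\nu=\nu^9,\qquad t_\nu=6\sum_{N\le l<\nu}w_l,\qquad \varepsilon_\nu=\exp\Big(-\sum_{N\le l<\nu}K_l\Big).$$
Take $N$ so large that $\sup t_\nu<(b-a)/2$ and that, for all $\nu\ge N$,
$$K_\nu\ge Cw_\nu^{-4},\qquad \frac{3^{-K_\nu}}{2w_\nu}\le e^{-K_\nu},\qquad 2K_\nu^{-2}<\min\Big(\frac{w_\nu}4,\frac1{2CK_\nu}\Big).\tag{6}$$
Write $\operatorname{dist}(c)=\big||c|-R\big|$, and define
$$U_\nu=\{c\in\mathbb C:\operatorname{dist}(c)>t_\nu\},$$
$$P_\nu=\{z\in Z_{K_\nu}:\ |\operatorname{Im}z|\ge w_\nu/4,\ \ t_\nu+w_\nu\le\operatorname{dist}(z)\le t_\nu+3w_\nu\}.$$

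We construct real holomorphic functions $E_\nu$ on $U_\nu$ that tend to $0$ at infinity and satisfy $|E_\nu|\le\varepsilon_\nu$. Start with $E_N=1$ on $|c|<R$ and $E_N=0$ on $|c|>R$.

**Inductive step.** Suppose that $E_\nu$ is given, and drop the index $\nu$ from $w,K,t$. Let $\mathcal C$ be the positively oriented boundary of the annulus $\{\operatorname{dist}\le t+2w\}$. Its length is $4\pi R<4\pi$. Cauchy's formula gives, on both components of $U_{\nu+1}$,
$$E_\nu(c)=\frac1{2\pi i}\int_{\mathcal C}\frac{E_\nu(\zeta)}{c-\zeta}\,d\zeta .$$

For each $\zeta\in\mathcal C$, choose points $x_1(\zeta),\dots,x_K(\zeta)$ as in Lemma 1(c). They belong to $P_\nu$. Taking the first admissible tuple in a fixed ordering of the finitely many possible tuples makes this choice Borel in $\zeta$.

Put $\lambda_l(\zeta)=\prod_{m\ne l}(\zeta-x_m)/(x_l-x_m)$. By Lemma 1(b), $|\lambda_l|\le(CK)^K$. We have
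$$\frac1{c-\zeta}-\sum_{l=1}^K\frac{\lambda_l(\zeta)}{c-x_l}=\frac1{c-\zeta}\prod_{l=1}^K\frac{\zeta-x_l}{c-x_l},\tag{7}$$
because both sides are rational in $c$, vanish at infinity, and have the same simple poles and residues.

For $c\in U_{\nu+1}$ we have $|c-\zeta|\ge4w$ and $|c-x_l|\ge3w$, while $|\zeta-x_l|\le w$. So (7) has modulus at most $3^{-K}/(4w)$. Define
$$Q(c)=\frac1{2\pi i}\int_{\mathcal C}E_\nu(\zeta)\sum_{l=1}^K\frac{\lambda_l(\zeta)}{c-x_l(\zeta)}\,d\zeta .$$
This is a finite sum of simple fractions with poles in $P_\nu$, and each residue has modulus at most $2\varepsilon_\nu(CK)^K$. By (6),
$$|E_\nu-Q|\le \varepsilon_\nu\frac{3^{-K}}{2w}\le\varepsilon_{\nu+1}\quad\text{on }U_{\nu+1}.$$
Since $E_\nu$ is real and $P_\nu$ is invariant under conjugation, $Q_\nu(c)=\frac12\big(Q(c)+\overline{Q(\bar c)}\big)$ has the same properties. Its residues are symmetric. Set $E_{\nu+1}=E_\nu-Q_\nu$.

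**The pole system.** Take all the points of all the sets $P_\nu$. Give a point of $P_\nu$ its vector $k$ from Lemma 1(a), the radius $\delta=K_\nu^{-2}$, and the coefficient $A$ equal to the residue of $Q_\nu$ there.

By (6) and Lemma 1(b), the closed discs around the points of $P_\nu$ miss $\mathbb R$ and are pairwise disjoint. They lie in $\{t_\nu<\operatorname{dist}<t_{\nu+1}\}$, so discs from different steps are disjoint too.

Since $\log\varepsilon_\nu=-\nu^{10}/10+O(\nu^9)$, the contribution of $P_\nu$ to (4) is at most
$$CK_\nu^2\,\big(2\varepsilon_\nu(CK_\nu)^{K_\nu}\big)^{1/2}K_\nu^4\,e^{LCK_\nu}=\exp\Big(-\frac{\nu^{10}}{20}+O(\nu^9\log\nu)\Big).$$
This proves (4).

Finally, if $|c|\le a$ or $|c|\ge b$, then $c$ lies in every $U_\nu$, and
$$\sum_{N\le l<\nu}Q_l(c)=E_N(c)-E_\nu(c)\longrightarrow E_N(c).$$
This proves (5). ∎

## 4. Realizing a frequency curve with poles

**Proposition 3.** *Let $\rho>0$. Take a pole system, symmetric vectors $v_j\in\Lambda^\perp$, and a real vector $v_*\in\Lambda^\perp$. Assume that*
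$$\sum_j\mu_j\le\frac1{40},\qquad\text{where }\ \mu_j=3|v_j|^{1/2}\delta_j^{-2}e^{(\rho+3)\|k_j\|}.\tag{8}$$
*Put*
$$\Omega(c)=q(c)+v_*+\sum_j\frac{v_j}{c-z_j}.$$
*Then there are real holomorphic periodic maps $X^{(1)},X^{(2)}:S_\rho\to\mathbb C^n$, and real analytic diffeomorphisms $\Gamma_c$ of $\mathbb T^n$ for $c\in\mathbb R$, such that*
$$D\Gamma_c(\theta)\,\big(\Omega(0)+cX^{(1)}(\theta)+c^2X^{(2)}(\theta)\big)=\Omega(c).\tag{9}$$
*Both $\Gamma_c(\theta)$ and $D\Gamma_c(\theta)$ are continuous in $(\theta,c)$.*

*Proof.* Discard the indices with $v_j=0$. In Steps 1–3 we assume that $J$ is finite. Let $O_j=\{\delta_j<|c-z_j|<2\delta_j\}$. Derivatives $D$ are taken in the angle variables.

**Step 1: removing one pole.** Fix $j$ and drop it from the notation. Put
$$\sigma=|v|^{1/2},\qquad u=\frac{v}{2\sigma k_3\operatorname{Im}z},\qquad s=\frac1{c-z}.$$
Then $k\cdot u=0$ and $|u|\le\sigma/\delta$. For $(y,c)\in S_{\rho+3}\times O$ define
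$$G(y,c)=y+g(y,c),\qquad g(y,c)=\frac{i}{k_3}\log\big(1+\sigma s\,e^{ik\cdot y}\big)\,e_3+s\,e^{-ik\cdot y}\,u .$$
Here $|\sigma se^{ik\cdot y}|\le\mu/3<1/2$, and we use the principal logarithm. The map $g$ is holomorphic and periodic in $y$. It satisfies
$$|g|\le\mu\ \text{ on }S_{\rho+3}\times O,\qquad |Dg|\le\mu\ \text{ on }S_{\rho+2}\times O,\tag{10}$$
the second bound by Cauchy's estimate. The formula also shows that $g_{\bar\jmath}(\bar y,\bar c)=\overline{g_j(y,c)}$.

Write $x=G(y,c)$. Then $k\cdot x=k\cdot y+i\log(1+\sigma se^{ik\cdot y})$, so
$$e^{-ik\cdot x}=e^{-ik\cdot y}+\sigma s.\tag{11}$$
Since $\Omega-q$ takes values in $\Lambda^\perp$, (3) gives
$$P:=k\cdot\Omega(c)=k_3(c-z)(c-\bar z).$$
Differentiating in the direction $\Omega(c)$ and using (11), we obtain
$$DG(y,c)\,\Omega(c)=\Omega(c)-\frac{\sigma Ps}{k_3}e^{ik\cdot x}e_3-iPs\big(e^{-ik\cdot x}-\sigma s\big)u .$$
As $Ps=k_3(c-\bar z)$, this says that
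$$DG(y,c)\,\Omega(c)=Y(G(y,c),c),\tag{12}$$
where
$$Y(x,c)=\Omega(c)+i\sigma k_3\frac{c-\bar z}{c-z}\,u-(c-\bar z)\big(\sigma e^{ik\cdot x}e_3+ik_3e^{-ik\cdot x}u\big).$$
The residue of $Y$ at $c=z$ is
$$v+i\sigma k_3(2i\operatorname{Im}z)\,u=0 .$$
Hence $Y=Y_j$ is holomorphic on all of $\mathbb C^n\times D_j$.

**Step 2: gluing.** Let $h$ be holomorphic on $O_j$ with $|h|\le M$. Its Laurent series splits it as $h=h^++h^-$. Here $h^+$ is holomorphic on $D_j$, and $h^-$ is holomorphic on $|c-z_j|>\delta_j$ and vanishes at infinity.

The Cauchy bounds on the Laurent coefficients give $|h^+|\le4M$ for $|c-z_j|\le3\delta_j/2$, and $|h^-|\le2M$ for $|c-z_j|\ge3\delta_j/2$. Using $h=h^++h^-$ on the remaining parts of their domains, we get
$$|h^\pm|\le5M.\tag{13}$$
The splitting is linear and preserves holomorphic dependence on parameters.

Let $U=\mathbb C\setminus\bigcup_j\{|c-z_j|\le\delta_j\}$. This open set contains $\mathbb R$, and $U\cap D_j=O_j$. Let $\mathcal B$ be the set of real holomorphic maps $\gamma:S_{\rho+1}\times U\to\mathbb C^n$ that are periodic in $\theta$ and satisfy $\sup|\gamma|\le1/4$. It is complete for the supremum norm. For $\gamma\in\mathcal B$ put
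$$h_j(\theta,c)=g_j(\theta+\gamma(\theta,c),c)\qquad(c\in O_j),$$
$$(T\gamma)(\theta,c)=-\sum_j\big(h_j^-(\theta,c)-h_j^-(\theta,0)\big)\qquad(c\in U).$$

The point $\theta+\gamma$ lies in the convex set $S_{\rho+2}$. So (8), (10) and (13) give $\sup|T\gamma|\le10\sum\mu_j\le1/4$, and they show that $T$ is Lipschitz with constant $1/4$. The symmetry of the $g_j$ makes $T\gamma$ real. Thus $T$ has a fixed point $\gamma\in\mathcal B$.

Put $\Gamma(\theta,c)=\theta+\gamma(\theta,c)$, and note that $\Gamma(\theta,0)=\theta$. For $c\in O_j$, the fixed point equation gives
$$G_j(\Gamma(\theta,c),c)-\theta=\gamma+h_j=h_j^+(\theta,c)+h_j^-(\theta,0)-\sum_{l\ne j}\big(h_l^-(\theta,c)-h_l^-(\theta,0)\big).$$
The right side is holomorphic on $S_{\rho+1}\times D_j$ and bounded by $10\sum\mu_l\le1/4$. Therefore $G_j(\Gamma(\theta,c),c)$ extends to a holomorphic map $\Psi_j$ on $S_{\rho+1}\times D_j$.

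By Cauchy's estimate, for $\theta\in S_\rho$,
$$|D\Gamma-I|\le\tfrac14\quad(c\in U),\qquad |D\Psi_j-I|\le\tfrac14\quad(c\in D_j).\tag{14}$$
These matrices are thus invertible, and their inverses have norm at most $4/3$.

**Step 3: the singularities cancel.** On $S_\rho\times U$ define
$$X(\theta,c)=D\Gamma(\theta,c)^{-1}\,\Omega(c).$$
For $c\in O_j$, the chain rule and (12) give
$$X(\theta,c)=D\Psi_j(\theta,c)^{-1}\,Y_j(\Psi_j(\theta,c),c).$$
The right side is holomorphic on $S_\rho\times D_j$. Hence $X$ extends holomorphically to $S_\rho\times\mathbb C$.

For $|c|\ge2$ we have $|X|\le\frac43|\Omega(c)|=O(|c|^2)$. By Liouville's theorem, $X$ is a polynomial of degree at most two in $c$. Its coefficients are real, holomorphic and periodic in $\theta$, and $X(\theta,0)=\Omega(0)$.

For real $c$, the map $\Gamma_c=\Gamma(\cdot,c)$ is real, so by (14) it induces an analytic diffeomorphism of $\mathbb T^n$. This proves the proposition for finite $J$.

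**Step 4: infinitely many poles.** Exhaust $J$ by finite sets $J_1\subset J_2\subset\cdots$, each invariant under the involution. Use a superscript $N$ for the objects built from $J_N$.

For $M>N$, the restriction of $\gamma^N$ to $S_{\rho+1}\times U^M$ belongs to $\mathcal B^M$. Comparing the two fixed point equations on this domain gives
$$\sup|\gamma^M-\gamma^N|\le\tfrac14\sup|\gamma^M-\gamma^N|+10\sum_{j\notin J_N}\mu_j .$$
So $\gamma^N$ converges uniformly on $S_{\rho+1}\times\mathbb R$, and $D\gamma^N$ converges uniformly on $S_\rho\times\mathbb R$. The limit $\Gamma_c$ is real and holomorphic in $\theta$, satisfies the first bound in (14), and has the stated continuity.

For real $c$ we have $|v_j/(c-z_j)|\le\mu_j$, so $\Omega^N\to\Omega$ uniformly on $\mathbb R$. Thus, for each real $c$,
$$X^N(\cdot,c)\longrightarrow(D\Gamma_c)^{-1}\Omega(c)\quad\text{uniformly on }S_\rho .$$
The coefficients of a quadratic polynomial are fixed linear combinations of its values at $-1,0,1$. Hence the coefficients of $X^N$ converge uniformly on $S_\rho$, and (9) holds in the limit. ∎

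## 5. A frequency curve that is resonant away from the origin

For $m\ge1$ put
$$b_m=3^{-m},\qquad a_m=(1-2^{-m^2})\,b_m .$$
Then $b_{m+1}<a_m<b_m$. Let $W_m$ be the series given by Lemma 2 for the annulus $a_m<|c|<b_m$. These annuli are disjoint, so the union of their pole systems is a pole system.

Fix any $\rho>0$. Let $M_m$ be the sum (4) for $W_m$, with $L=\rho+3$. Choose a decreasing sequence $\eta_m\in(0,2^{-m}]$ such that
$$3(2\eta_m)^{1/2}M_m\le2^{-m}/40 .$$

We assign a coordinate $\iota(m)$ to each annulus, with period $\kappa$ in $m$:

* If $n\ge5$, let $\kappa=2$, with $\iota(m)=4$ for odd $m$ and $\iota(m)=5$ for even $m$.
* If $n=4$, let $\kappa=1$ and $\iota(m)=4$ for all $m$.

Choose $\beta_m\in\alpha_1\mathbb Q$ with $|\beta_m-\alpha_{\iota(m)}|\le\eta_m$. Put $\tau_m=\beta_m-\beta_{m+\kappa}$, so that $|\tau_m|\le2\eta_m$. Define
$$\Omega(c)=q(c)+\sum_{m\ge1}\tau_m\big(1-W_m(c)\big)e_{\iota(m)} .$$

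This curve has the form required by Proposition 3, with $v_*=\sum\tau_me_{\iota(m)}$ and with $v_j=-\tau_mA_je_{\iota(m)}$ at the poles of $W_m$. The choice of $\eta_m$ gives (8). Since $W_m(0)=1$, we have $\Omega(0)=\alpha$. The proposition therefore yields
$$X_c=\alpha+cX^{(1)}+c^2X^{(2)},\qquad D\Gamma_c\,X_c=\Omega(c)\quad(c\in\mathbb R).\tag{15}$$

Set $a_l=\infty$ for $l\le0$, and let
$$I_m=\{c\in\mathbb R:\ b_m\le|c|\le a_{m-\kappa}\},\qquad I=\bigcup_{m\ge1} I_m .$$
Let $c\in I_m$, and consider the indices $l\equiv m\pmod\kappa$. By (5), $W_l(c)=0$ if $l\ge m$, and $W_l(c)=1$ if $l<m$. The resulting sum telescopes:
$$\Omega_{\iota(m)}(c)=\alpha_{\iota(m)}+\tau_m+\tau_{m+\kappa}+\tau_{m+2\kappa}+\cdots=\beta_m .$$
Since $\Omega_1\equiv\alpha_1$ and $\beta_m\in\alpha_1\mathbb Q$, there is $\ell_m\in\mathbb Z^n\setminus\{0\}$ such that
$$\ell_m\cdot\Omega(c)=0\quad\text{for all }c\in I_m.\tag{16}$$

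When $\kappa=2$, consecutive sets $I_m$ overlap, because $a_{m-2}>b_{m-1}$. Therefore
$$\mathbb R\setminus I=\begin{cases}\{0\},&n\ge5,\\[2pt] \{0\}\cup\bigcup_m\{a_m<|c|<b_m\},&n=4.\end{cases}\tag{17}$$
Statements (15)–(17) prove Theorem D, after permuting coordinates so that $\alpha_1\neq0$. ∎

## 6. Drift of the actions

For a real analytic function $V$ on $\mathbb T^n$, consider the Hamiltonians
$$F_c(\theta,r)=X_c(\theta)\cdot r+c^2V(\theta)$$
on $\mathbb T^n\times\mathbb R^n$. Their flows are complete, because $\dot\theta=X_c(\theta)$ and the equation for $r$ is affine with bounded coefficients.

**Lemma 4.** *There are a real analytic $V$ and a null set $\mathcal N\subset I\times\mathbb T^n$ with the following property. If $c\in I$, every orbit of $F_c$ with $(c,\theta(0))\notin\mathcal N$ satisfies $\liminf_{|t|\to\infty}|r(t)|/|t|>0$.*

*Proof.* Let $V_0(\theta)=\sum_{k\in\mathbb Z^n}e^{-k\cdot k}e^{ik\cdot\theta}$. This function is real, even and entire, and none of its Fourier coefficients vanishes. For $\varphi\in\mathbb T^n$ put
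$$f_m(\varphi,c)=\int_{\mathbb T^n}V_0(\theta-\varphi)\,e^{-i\ell_m\cdot\Gamma_c(\theta)}\det D\Gamma_c(\theta)\,d\theta .$$
This is continuous in $(\varphi,c)$. For fixed $c$, it is the convolution of $V_0$ with a nonzero continuous function. It is therefore analytic in $\varphi$ and not identically zero, so its zero set in $\mathbb T^n$ is null.

By Fubini's theorem, we can fix $\varphi$ such that, for every $m$, $f_m(\varphi,c)\ne0$ for almost every $c\in I_m$. Put
$$V=V_0(\cdot-\varphi),\qquad V^c=V\circ\Gamma_c^{-1}.$$
A change of variables gives $\widehat{V^c}(\ell_m)=(2\pi)^{-n}f_m(\varphi,c)$.

For fixed $c$, use the symplectic coordinates $y=\Gamma_c(\theta)$, $p=D\Gamma_c(\theta)^{-\mathsf T}r$. By (15), the Hamiltonian $F_c$ becomes $\Omega(c)\cdot p+c^2V^c(y)$. Thus
$$y(t)=y(0)+t\Omega(c),\qquad \dot p=-c^2\nabla V^c(y).$$
Integrating the absolutely convergent Fourier series, we get
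$$\lim_{|t|\to\infty}\frac{p(t)}t=-c^2\Delta_c(y(0)),\qquad \Delta_c(y)=\sum_{k\cdot\Omega(c)=0}ik\,\widehat{V^c}(k)\,e^{ik\cdot y}.$$

The function $\Delta_c(y)$ is Borel in $(c,y)$. It is analytic in $y$, since its Fourier coefficients decay exponentially. By (16) and the choice of $\varphi$, it is not identically zero for almost every $c\in I$. For such $c$, its zero set is null. Hence
$$\mathcal N=\{(c,\theta)\in I\times\mathbb T^n:\ \Delta_c(\Gamma_c(\theta))=0\}$$
is null. The conclusion follows because $0\notin I$ and $|r|$ is comparable to $|p|$. ∎

**Lemma 5.** *Let $f:\mathbb T^d\to\mathbb T$ be smooth and without critical points. Then $f(\theta)$ is not constant on any $C^1$ Lagrangian torus $\mathcal T\subset\mathbb T^d\times\mathbb R^d$.*

*Proof.* Suppose that it is constant on $\mathcal T$. Then its Hamiltonian vector field $\xi=(0,-\nabla f)$ is symplectically orthogonal to $\mathcal T$, and hence tangent to $\mathcal T$. The derivative of $r\cdot\nabla f(\theta)$ along $\xi$ is $-\nabla f\cdot\nabla f<0$. So this function has no critical point on the compact manifold $\mathcal T$, which is impossible. ∎

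## 7. Proofs of Theorems A, B and C

Throughout this section, $V$ is the function given by Lemma 4.

### Theorem B: an action as the parameter

Take $n=d-1\ge5$ and $\alpha=(\omega_1,\dots,\omega_n)$. Write $\theta=(\theta',\theta_d)$ and $r=(r',r_d)$. Set
$$H=\omega_dr_d+F_{r_d}(\theta',r')=\omega\cdot r+r_d\,X^{(1)}(\theta')\cdot r'+r_d^2\big(X^{(2)}(\theta')\cdot r'+V(\theta')\big).$$
This has the form (1) and degree at most three in $r$. The action $r_d=c$ is conserved, and $(\theta',r')$ follows the flow of $F_c$. So the flow of $H$ is complete.

By (17) and Lemma 4, almost every orbit satisfies $\liminf_{|t|\to\infty}|r(t)|/|t|>0$.

A transitive Lagrangian torus lies in a level set $\{r_d=c\}$. Suppose that $c\ne0$, so that $c\in I_m$ for some $m$. With this $c$ fixed, put $f(\theta)=\ell_m\cdot\Gamma_c(\theta')\bmod2\pi$. This function has no critical points. By (15) and (16), it is constant along the orbits in that level set, and hence constant on the torus. This contradicts Lemma 5. ∎

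### Theorems A and C: the energy as the parameter

Take $n=d\ge4$ and $\alpha=\omega$. At $r=0$, $c=0$, the function $F_c(\theta,r)-c$ vanishes and its $c$-derivative is $-1$. The analytic implicit function theorem gives a real analytic function $H$ near $\mathcal T_0$, vanishing on $\mathcal T_0$, such that $H=F_H$. Explicitly,
$$H=\omega\cdot r+H\,X^{(1)}(\theta)\cdot r+H^2\big(X^{(2)}(\theta)\cdot r+V(\theta)\big).\tag{18}$$
Since $H=O(|r|)$, this equation shows that $H$ has the form (1). Differentiating it gives
$$dH=\lambda\,(d_{\theta,r}F_c)\big|_{c=H},\qquad \lambda=\big(1-\partial_cF_c\big|_{c=H}\big)^{-1}.$$

Choose $r_0$ so small that, on $B=\mathbb T^d\times\{|r|\le r_0\}$,
$$\tfrac12\le\lambda\le2,\qquad |\partial H/\partial r_1|\ge|\omega_1|/2 .$$
These bounds have two consequences.

(i) An orbit of $H$ in $B\cap\{H=c\}$ is an orbit of $F_c$, reparametrized with speed between $1/2$ and $2$.

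(ii) The map $(\theta,r)\mapsto(\theta,H,r_2,\dots,r_d)$ is injective on $B$, and its Jacobian is bounded away from zero.

Let $\mathcal S$ be the set of points whose forward or backward orbit stays in $B$. By (i), a point of $\mathcal S$ with energy $c$ has a bounded half-orbit under $F_c$. Lemma 4 then gives
$$\mathcal S\subset\{H\notin I\}\cup\{(H,\theta)\in\mathcal N\}.\tag{19}$$
By (ii), the second set on the right is null.

**The case $d\ge5$.** By (17) and (18),
$$\{H\notin I\}=\{H=0\}\subset\{\omega\cdot r=0\}.$$
So $\mathcal S$ is null, which is assertion 2 of Theorem A.

A transitive Lagrangian torus in $B$ lies in a level set $\{H=c\}$. If $c\ne0$, then $c\in I_m$ for some $m$. By (i), (15) and (16), the function $\ell_m\cdot\Gamma_c(\theta)\bmod2\pi$ is then constant on the torus, contradicting Lemma 5. Hence $c=0$, which gives assertion 1. This proves Theorem A.

**The case $d=4$.** There is $C_1$ such that $|H|\le C_1|r|$ on $B$. By (17) and the bound $a_m\ge b_m/2$,
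$$\operatorname{Leb}\big([-C_1\varepsilon,C_1\varepsilon]\setminus I\big)\le2\sum_{m:\ 3^{-m}\le2C_1\varepsilon}2^{-m^2}=O(\varepsilon^N)$$
for every $N$. By (ii) and (19), the same bound holds for the measure of $\mathcal S\cap\{|r|\le\varepsilon\}$. This proves Theorem C. ∎

**Remark.** The actions are constant along orbits in the exceptional hypersurfaces, namely $\{\omega\cdot r=0\}$ in Theorem A and $\{r_d=0\}$ in Theorem B. These hypersurfaces are therefore foliated by invariant Lagrangian tori. This agrees with the theorem of [EFK] that an analytic KAM torus is never isolated. Our examples show that, for $d\ge5$, the accumulating tori found there can all lie in one hypersurface.
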